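# Crossing probabilities with free boundary conditions: an exact formula for every SLE$(\kappa,\rho_-,\rho_+)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the probability that SLE$(\kappa,\rho_-,\rho_+)$ hits a boundary arc, for all values of the three parameters. The answer is a contour integral of a Virasoro conformal block against an explicit product. It gives the limiting crossing probabilities of the fuzzy Potts models with free boundary conditions, whenever their interfaces converge. We also find the law of the extremal distance between the curve and the arc.

## 1. Introduction

### 1.1. Definition of the fuzzy Potts model

Let $\Omega$ be a Jordan domain, and let $\Omega^\delta\subset\delta\mathbb Z^2$ be simply connected graphs whose boundaries converge to $\partial\Omega$ as curves. Fix $Q\in[1,4)$ and $p_R\in(0,1)$. The critical random-cluster measure with free boundary conditions gives weight $Q^{e/2+k}$ to a spanning subgraph with $e$ edges and $k$ components. Colour each component independently, red with probability $p_R$ and blue otherwise. This is the *fuzzy Potts model*. For $Q=2,3$ and $p_R=1/Q$, the red vertices are those carrying a given spin in the Ising or three-state Potts model.

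Write $[ab]$ for the clockwise boundary arc from $a$ to $b$. Paint the outside of $[ab]$ red and the outside of $[ba]$ blue, without changing the measure. This creates an interface from $a$ to $b$ with red on its left. It has two versions, depending on which colour may connect diagonally. Consider the following property.

**(I)** For all $a\ne b$, both versions converge in law, uniformly up to reparametrization, to SLE$(\kappa,\rho_-,\rho_+)$ from $a$ to $b$. The force points are immediately to the left and right of $a$, and $\rho_\pm>-2$ and $\kappa$ are given by
$$\kappa=\frac4\pi\arccos\Big(-\frac{\sqrt Q}2\Big),\qquad \rho_-+\rho_+=\kappa-6,\qquad \frac{\sin(\pi\rho_+/2)}{\sin(\pi\rho_-/2)}=\frac{1-p_R}{p_R}.\tag{1.1}$$

Benoist, Duminil-Copin and Hongler [BDH] proved (I) for the Ising model. The relation (1.1) is due to Miller, Sheffield and Werner [MSW1, MSW2]. Köhler-Schindler and Lehmkuehler [KL, Section 4] derive the convergence of these interfaces from that of the random-cluster loops to CLE, which is known for $Q=2$. Conformal invariance of the random-cluster model has been announced for all $Q\in[1,4]$ in [OAI]. We keep (I) as a hypothesis in our one lattice statement. All statements about SLE are unconditional.

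### 1.2. Main results

From now on $\kappa\in(0,4]$ and $\rho_\pm>-2$ are arbitrary. Put
$$t=\frac\kappa4,\quad \mathsf c=13-6t-\frac6t,\quad h_y=\frac{y^2-(1-t)^2}{4t},\quad W=\rho_++2,\quad W'=\rho_-+\rho_++4 .$$
For $y_1,y_2>1-t$, define the absolutely convergent product
$$D_{y_1,y_2}(h)=\prod_{m,n\ge0}\frac{1-h/h_{y_2+2m+2tn}}{1-h/h_{y_1+2m+2tn}},$$
which is a ratio of double Gamma functions. Set
$$M_{W,W'}=D_{1-t+W,\,1-t+W'},\qquad A_W=D_{2+t,\,3+t}\;D_{1+2t,\,1+3t}\;D_{2+2t,\,1+3t-W},$$
the latter for $W<2t$.

Let $\Delta_W=h_{W/2-t}$. Let $H_W(h,q)=1+O(q)$ be Zamolodchikov's elliptic conformal block with central charge $\mathsf c$, external weights $(0,0,\Delta_W,\Delta_W)$ and internal weight $h$. This power series is recalled in Section 2.1. With $\theta_j$ the Jacobi theta constants of nome $q$, put
$$\Pi_W(q)=(\theta_3\theta_4)^{-4\Delta_W}\prod_{n\ge1}(1-q^{2n})^{(\mathsf c-1)/2}.$$
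Finally, let $\mathcal C$ be the parabola traced by $h_y$ as $y$ runs along $\mathbb R+i$ from left to right.

Take $a,b,c,d\in\partial\Omega$ in clockwise order. Let $r$ be the extremal distance between $[ab]$ and $[cd]$, and let $q=e^{-\pi r}$. Let $\gamma$ be an SLE$(\kappa,\rho_-,\rho_+)$ from $a$ to $b$. It can hit $[cd]$ exactly when $\rho_+<\kappa/2-2$, that is, when $W<2t$.

**Theorem 1.** *If $\rho_+<\kappa/2-2$, the probability that $\gamma$ avoids $[cd]$ is the absolutely convergent integral*
$$F(r)=\frac{\Pi_{W'}(q)}{2\pi i}\int_{\mathcal C}M_{W,W'}(h)\,A_W(h)\,q^h\,H_{W'}(h,q)\,\frac{dh}{-h}.$$

The theorem also covers $\kappa'>4$. By duality and reversibility [MS], for $\rho'_->-2$ and $\rho'_+>\max(-2,\kappa'/2-4)$, the right boundary of SLE$(\kappa',\rho_-',\rho_+')$ is an SLE$(\kappa,\frac\kappa2-2+\frac\kappa4\rho_-',\kappa-4+\frac\kappa4\rho_+')$ with $\kappa=16/\kappa'$.

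The model for such results is Cardy's formula [Car], proved by Smirnov [Sm]. Its extension to SLE$(\kappa)$ [RoS], the Ising formula for alternating boundary conditions [Iz], and Cai's boundary connectivities of CLE [Cai] all solve ordinary differential equations coming from null vectors. For the Ising model with free boundary conditions, the crossing probability was measured in [LLS] and shown to converge in [BDH], where its value was left open. Lapalme and Saint-Aubin [LS] proposed a sixth-order equation for it, using a null vector special to $\mathsf c=1/2$. For generic parameters no null vector gives such an equation.

The closest result valid for all parameters is that of Ang, Holden and Sun [AHS], which involves three marked points and hence no cross-ratio. Conformal block formulas have recently been derived for bulk correlations of CLE [JSW, CJSW]; see the overview [C+]. As in [CJSW], we pair blocks of central charges $\mathsf c$ and $26-\mathsf c$. The contour $\mathcal C$ is the one used by Ribault and Santachiara [RiS].

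**Theorem 2.** *Assume* (I). *The probability that a red path joins $[ab]$ to $[cd]$ in $\Omega^\delta$ converges to $1-F(r)$, with the parameters* (1.1). *The limit is the same if diagonal steps are allowed.*

**Corollary 3.** *In Theorem 1, let $\kappa\ge1$ and $h_*=h_{1-t+W}$. As $r\to\infty$,*
$$1-F(r)\sim K e^{-\pi h_*r},\qquad K=A_W(h_*)\lim_{h\to h_*}(1-h/h_*)M_{W,W'}(h).$$

Here are two checks, not used in the proofs.

- The right boundary of SLE$(6)$ has parameters $(\frac83,-\frac23,-\frac43)$. Then $h_*=\frac13$, and the product telescopes to $K=\Gamma(\frac56)/(\Gamma(\frac32)\Gamma(\frac43))$, the constant in Cardy's formula.
- For the Ising model, $h_*=\frac16$ and $K\approx0.832$. At $r=6.928$ this gives $0.0221$, while [LS] measured $0.02215\pm0.00015$.

### 1.3. Extremal distance to an arc

If $\gamma$ avoids $[cd]$, let $R$ be the extremal distance between $[cd]$ and $\gamma$ in the component of $\Omega\setminus\gamma$ adjacent to $[cd]$. Otherwise let $R=0$. Note that $R\le r$.

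Let $H_W^*(h,q)$ be the elliptic block obtained from $H_W(h,q)$ by replacing $\mathsf c$ with $26-\mathsf c$ and each weight $\Delta$, internal or external, with $1-\Delta$. For $\varepsilon>0$ put
$$I_\varepsilon(h)=\int_0^{e^{-\pi\varepsilon}}q^{-h}\,\frac{H_W^*(h,q)}{\Pi_W(q)}\,\frac{dq}q .$$
This is defined for $\operatorname{Re}h$ very negative, and is continued analytically by integrating the power series term by term.

**Theorem 4.** *For all $\kappa\in(0,4]$, $\rho_\pm>-2$ and $0<\varepsilon<r$,*
$$\mathbb P(R>\varepsilon)=\frac{\Pi_{W'}(q)}{2\pi i}\int_{\mathcal C}M_{W,W'}(h)\,I_\varepsilon(h)\,q^h\,H_{W'}(h,q)\,dh .$$

### 1.4. Organization of the paper

Section 2 defines conformal blocks and proves an inversion formula for them. Section 3 quotes two results on SLE. In Section 4 we show that the blocks $H^*$ diagonalize the uniformization of the domain to the right of $\gamma$, which gives Theorem 4. In Section 5 we show that $I_\varepsilon(h)\to-A_W(h)/h$, which gives Theorem 1. Section 6 treats the lattice model.

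## 2. Definition and properties of conformal blocks

### 2.1. Four-point blocks

The block with central charge $\mathsf c$, weights $\Delta_1,\dots,\Delta_4$ at $(x_1,\dots,x_4)=(0,x,1,\infty)$, and internal weight $h$ is the formal series
$$\mathcal F(x)=x^{h-\Delta_1-\Delta_2}\sum_{|Y|=|Y'|}x^{|Y|}\varrho_Y(\Delta_2,\Delta_1)\,(G^{-1})_{YY'}\,\varrho_{Y'}(\Delta_3,\Delta_4).\tag{2.1}$$
Here $Y=(n_1\ge n_2\ge\cdots)$ and $Y'$ are partitions, $G$ is the Gram matrix of the vectors $L_{-n_1}L_{-n_2}\cdots|h\rangle$ in the Verma module, and
$$\varrho_Y(\Delta,\Delta')=\prod_i\Big(h+n_i\Delta-\Delta'+\sum_{j>i}n_j\Big).$$

Let $r$ be the extremal distance between $[0,x]$ and $[1,\infty)$ in $\mathbb H$, and write $q=e^{-\pi r}=e^{i\pi\tau}$. Then $x=\theta_2^4/\theta_3^4$, and $q(x)$ is holomorphic on $\mathbb C\setminus[1,\infty)$ with $|q|<1$. With $\eta=q^{1/12}\prod(1-q^{2n})$, we have
$$\frac{dq}q=\frac{dx}{x(1-x)\theta_3^4},\qquad x(1-x)\theta_3^{12}=16\eta^{12}.\tag{2.2}$$
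Following [Za], define $H(h,q)=\sum_NH_N(h)q^N$ by
$$\mathcal F=(16q)^h\,x^{-\Delta_1-\Delta_2}(1-x)^{-\Delta_2-\Delta_3}\theta_3^{-4\sum\Delta_j}\prod_{n\ge1}(1-q^{2n})^{(\mathsf c-1)/2}\,H(h,q).\tag{2.3}$$

A star denotes the same object for the data $(26-\mathsf c,1-\Delta_j,1-h)$. The coefficients are polynomial in the $\Delta_j$ and rational in $h$. By the Kac determinant formula, $H_N(h_y)$ has poles only at real $y$, and $H_N^*(h_y)$ only at real $y$ with $|y|\ge1+t$.

### 2.2. Blocks with a degenerate insertion

In the rest of this section the central charge is $\mathsf c=13-6s-6/s$, with $s\neq0$ real. Write
$$\Delta(\nu)=\frac{\mathsf c-1}{24}+\frac{s\nu^2}4,\qquad \Delta_j=\Delta(\nu_j),\qquad h=\Delta(\nu),\qquad \Delta_0=\frac3{4s}-\frac12 .$$
Changing $s$ to $-s$ gives the starred data. We have $\Delta(y)=h_y$ when $s=1/t$, and $\Delta(y/t)=h_y$ when $s=t$.

Add a point $w$ of weight $\Delta_0$. The BPZ equation for a Möbius covariant function is
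$$\Big[s\,\partial_w^2+\sum_j\Big(\frac{\partial_{x_j}}{x_j-w}-\frac{\Delta_j}{(x_j-w)^2}\Big)\Big]Z=0.\tag{2.4}$$
If $x_1,x_2$ are replaced by a single point of weight $h$ at $0$, it becomes a hypergeometric equation in $w$. Let $Z_0(w)$ be a solution of the latter. The operator product expansion turns $Z_0$ into a covariant formal solution of (2.4),
$$Z=x^{h-\Delta_1-\Delta_2}\sum_Nx^NZ_N(w).$$
This is standard algebra [BPZ, ILT]. One replaces $\varrho_{Y'}$ in (2.1) by the Ward operators $\mathcal L_{-Y'}$ applied to $Z_0$.

By homogeneity, each $\mathcal L_{-n}$ acts as $(1-w^{-n})w\partial_w+(n-1)\Delta_0w^{-n}+\text{const}$. This has two consequences.

**(B1)** Put $v=1/w$. Removing higher derivatives with the hypergeometric equation gives $Z_N=a_N(v)Z_0+b_N(v)\,v(1-v)\partial_vZ_0$, with polynomials $a_N,b_N$ independent of $Z_0$.

**(B2)** At $x_j$, $j=3,4$, the local exponents are $\frac12(1-\frac1s\pm\nu_j)$. On the leading coefficient there, $\mathcal L_{-n}$ acts as it does on a three-point function. So the leading coefficient of $Z$ is that of $Z_0$ times the block (2.1), with $\Delta_j$ replaced by $\Delta(\pm\nu_j+\frac1s)$.

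We now pass to the elliptic form of (2.4), as in [FLNO]. Let $w=(\mathrm{dn}/\mathrm{cn})^2(\theta_3^2z)$. The points $x_1,\dots,x_4$ correspond to $\omega_1=\frac{\pi+\pi\tau}2$, $\omega_2=\frac{\pi\tau}2$, $\omega_3=0$, $\omega_4=\frac\pi2$.

Let $\tilde Z$ be $Z$ expressed in the coordinate $z$ at $w$ and in the coordinates $(z-\omega_j)^2$ at $x_j$. Up to a constant,
$$\tilde Z=w'(z)^{\Delta_0}\,x^{\Delta_1+\Delta_2}(1-x)^{\Delta_2+\Delta_3}\theta_3^{4\sum_{j\ge1}\Delta_j}\,Z .$$
With $L=\theta_1'/\theta_1$ and $e=\theta_1'''(0)/3\theta_1'(0)$, equation (2.4) becomes
$$\Big[s\partial_z^2+L(2z)\partial_z+4q\partial_q+\big(\Delta_0-\tfrac{\mathsf c}2\big)L'(2z)+\big(\Delta_0+\tfrac{\mathsf c}2\big)e+4\sum_{j\ge1}\Delta_jL'(z-\omega_j)\Big]\tilde Z=0 .$$
Put $\tilde Z=\theta_1(2z)^{-1/(4s)}\eta^{\Delta_0+\mathsf c/2}\Psi$. Using $4q\partial_q\theta_1=-\theta_1''$, $\;4q\partial_q\log\eta=-e$ and $4L'(2z)=\sum_jL'(z-\omega_j)$, we get
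$$\frac4s\,q\partial_q\Psi=-\Psi''+V\Psi,\qquad V=\sum_{j=1}^4\sum_{m\in\mathbb Z}\frac{\nu_j^2-\frac14}{\sin^2(z-\omega_j+m\pi\tau)}.\tag{2.5}$$
The hypergeometric equation becomes
$$-\psi''+\Big(\frac{\nu_3^2-\frac14}{\sin^2z}+\frac{\nu_4^2-\frac14}{\cos^2z}\Big)\psi=\nu^2\psi.\tag{2.6}$$

**Lemma 5.** *There are power series $\alpha=1+O(q)$ and $\beta=O(q)$, whose coefficients are respectively even and odd $\pi$-periodic trigonometric polynomials in $z$, such that $q^{s\nu^2/4}(\alpha\psi+\beta\psi')$ solves* (2.5) *whenever $\psi$ solves* (2.6). *Moreover,*
$$\alpha(0)+(\tfrac12+\nu_3)\beta'(0)=H(h,q),\tag{2.7}$$
*where $H$ is the block whose third weight is $\Delta(\nu_3+\frac1s)$.*

*Proof.* The $q$-coefficients of $v-\cos^2z$ are even trigonometric polynomials divisible by $\sin^2z\cos^2z$. At $q=0$ we have $v(1-v)\partial_v=-\frac14\sin(2z)\partial_z$. The factor $\Psi/Z$ is a product of powers of $q$, $\sin z$ and $\cos z$, times a series with even trigonometric coefficients. So (B1) gives the first claim.

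For (2.7), take $\psi\sim z^{1/2+\nu_3}$ and apply (B2). Since $\theta_1'(0)=2\eta^3$, the total power of $\eta$ is $\Delta_0+\frac{\mathsf c}2-\frac3{4s}=\frac{\mathsf c-1}2$, as in (2.3). Exceptional values of $\nu_3$ follow by continuity. ∎

### 2.3. Convergence and bounds

Convergence of blocks in the Liouville range is studied in [BGKRX]. We need bounds uniform in $h$, so we give a direct argument.

Put $\zeta=e^{2iz}$ and $\xi=q/\zeta$. Then $V$ is holomorphic in the bidisc $|\zeta|,|\xi|<1$ and vanishes at the origin. We look for solutions of (2.5) of the form
$$\Psi_\nu=q^{s\nu^2/4}e^{i\nu z}\chi_\nu,\qquad \chi_\nu=\sum_{j,k\ge0}\chi_{jk}\zeta^j\xi^k,\qquad\chi_{00}=1.$$
The equation becomes
$$\lambda_{jk}\chi_{jk}=(V\chi_\nu)_{jk},\qquad \lambda_{jk}=4\big(k/s-n(n+\nu)\big),\quad n=j-k.\tag{2.8}$$
The function $\psi_\nu=e^{i\nu z}\chi_\nu(\zeta,0)$ solves (2.6).

**Lemma 6.** *Fix $\delta>0$. The series $\chi_\nu$ and $H(h,\cdot)$ converge in the unit bidisc and disc, and are bounded on compact subsets uniformly in $|\operatorname{Im}\nu|\ge\delta$. If $s<0$, the bounds are also uniform for $\nu$ in compact sets avoiding a discrete subset of $\mathbb R$.*

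*Proof.* We have $|\lambda_{jk}|\ge4\delta|n|$, and $|\lambda_{kk}|=4k/|s|$. So the $|\lambda_{jk}|$ with $(j,k)\ne(0,0)$ are bounded below. For each $B$, the number of pairs with $|\lambda_{jk}|\le B$ is bounded uniformly in $\nu$. If $s<0$, then $|\lambda_{jk}|\to\infty$ locally uniformly in $\nu\in\mathbb C$, so both properties hold on compact sets avoiding a discrete set.

Use the algebra norm $\sum|\chi_{jk}|\rho^{j+k}$, with $\rho<1$. Call a pair bad if $|\lambda_{jk}|\le2\|V\|$. Let $T$ be multiplication by $V$ followed by division by $\lambda_{jk}$, and split it as $T_g+T_b$ according to whether the output monomial is good or bad. Then $S=(1-T_g)^{-1}$ has norm at most $2$, and $\chi_\nu=\sum_m(ST_b)^mS1$. Since $V$ raises the degree, the terms vanish once $m$ exceeds the number of bad pairs. This bounds $\chi_\nu$.

For nonreal $\nu$, $k/s-n(n+\nu)$ is nonzero for all integers $(k,n)\ne(0,0)$. So the normalized formal solution is unique even if finitely many negative powers of $\zeta$ are allowed at each order in $q$. Hence $\Psi_{\pm\nu}=q^{s\nu^2/4}(\alpha\psi_{\pm\nu}+\beta\psi'_{\pm\nu})$. Solving for $\alpha$ and $\beta$ gives
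$$q^{s\nu^2/4}\alpha=\frac{\Psi_{-\nu}\psi_\nu'-\Psi_\nu\psi_{-\nu}'}{2i\nu},\qquad q^{s\nu^2/4}\beta=\frac{\Psi_\nu\psi_{-\nu}-\Psi_{-\nu}\psi_\nu}{2i\nu}.\tag{2.9}$$

The factors $e^{\pm i\nu z}$ cancel. By Cauchy's estimate on $|q|=\rho^2$, the $N$-th coefficients of $\alpha$ and $\beta$ are $O(\rho^{-2N})$ on $|\zeta|=\rho$. Parity and the maximum principle extend this bound to $\rho\le|\zeta|\le1/\rho$. Now apply (2.7). ∎

We record two more facts. By Gauss's connection formula, when $\nu_3\notin\mathbb Z$, the coefficient of $z^{1/2+\nu_3}$ in $\psi_\nu$ is a nonzero constant, independent of $\nu$, times
$$d(\nu;\nu_3,\nu_4)=\frac{2^{-\nu}\,\Gamma(1+\nu)}{\Gamma\big(\frac{1+\nu-\nu_3+\nu_4}2\big)\Gamma\big(\frac{1+\nu-\nu_3-\nu_4}2\big)}.\tag{2.10}$$
Also, the *flip*
$$\Psi(z)\mapsto q^{1/(4s)}e^{-iz/s}\,\Psi(\tfrac{\pi\tau}2-z)$$
exchanges $\zeta$ with $\xi$, and $(\nu_3,\nu_4)$ with $(\nu_2,\nu_1)$. It preserves the form of (2.5), and by (2.8) it sends $\Psi_\nu$ to the solution of index $-\nu-1/s$.

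### 2.4. Orthogonality

Suppose that $\Psi$ solves (2.5), and that $\Psi^*$ solves it with $-s$ in place of $s$ and the same $V$. Then the form
$$\varpi=\frac4s\,\Psi\Psi^*\,dz+(\Psi\,\partial_z\Psi^*-\Psi^*\partial_z\Psi)\,\frac{dq}q\tag{2.11}$$
is closed. A direct substitution shows that flipping both solutions changes only its sign.

**Lemma 7.** *For $N\ge1$,*
$$\sum_{j+k=N}H_j(h)H_k^*(h+N)=0,\qquad \sum_{j+k=N}H_j(h+k)H_k^*(h+k)=0 .$$

*Proof.* It suffices to treat generic parameters. Let $\Delta(\nu')=h+N$. Use Lemma 5 to build $\Psi$ from a solution $\psi$ of index $\nu$, and $\Psi^*$ from a solution $\psi^*$ of index $\nu'$. Their product is $q^{-N}$ times a power series. As $\varpi$ is closed, the $q^0$ coefficient of their Wronskian does not depend on $z$.

For $\psi=\psi_{\pm\nu}$ and $\psi^*=\psi_{\pm\nu'}$, the shift $z\mapsto z+\pi$ multiplies this coefficient by $e^{i\pi(\pm\nu\pm\nu')}\ne1$. So it vanishes, and by bilinearity it vanishes for all $\psi,\psi^*$. Take $\psi\sim z^{1/2+\nu_3}$ and $\psi^*\sim z^{1/2-\nu_3}$, and let $z\to0$. By (2.7) we obtain the first identity.

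That identity says that the unitriangular matrices $X_{mn}=H_{n-m}(h+m)$ and $X^*_{mn}=H^*_{n-m}(h+n)$ satisfy $XX^*=1$. The second identity is $X^*X=1$. ∎

## 3. Two results on SLE

We return to the notation of the introduction. For $0<W<W'$, let $\gamma_{W,W'}$ be an SLE$(\kappa,W'-W-2,W-2)$ from $0$ to $\infty$ in $\mathbb H$. It is a simple transient curve that almost surely misses any given nonzero boundary point [MS, WW].

Let $\phi$ map the component of $\mathbb H\setminus\gamma_{W,W'}$ adjacent to $1$ onto $\mathbb H$, fixing $1$ and sending the first and last points of the curve on its boundary to $0$ and $\infty$. Put
$$f_{W,W'}(\ell)=-\log\phi^{-1}(e^{-\ell}).$$
By reflection, $f=f_{W,W'}$ is a univalent map of the strip $\mathbb S=\{|\operatorname{Im}\ell|<\pi\}$ into itself. It satisfies $f(0)=0$ and $f'(0)=1/\phi'(1)\le1$.

### 3.1. A result on composition

**Theorem 8** ([MS] for $\kappa<4$, [WW] for $\kappa=4$; see also [AHS]). *Let $W<W'<W''$. Sample $\gamma_{W',W''}$, and then independent copies of $\gamma_{W,W'}$ in the components to its right. Their concatenation has the law of $\gamma_{W,W''}$.*

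Thus $f_{W,W''}$ has the law of $f_{W',W''}\circ f_{W,W'}$, with independent factors.

### 3.2. A result on conformal derivatives

**Theorem 9** ([AHS, Theorem 1.1]). *For $h<h_{1-t+W}$, we have $\mathbb E[f_{W,W'}'(0)^{-h}]=M_{W,W'}(h)$.*

In [AHS] the answer is written with $\Gamma_b$, $b=\sqrt\kappa/2$. It is $\prod_\pm\Gamma_b\big(\frac{1-t+W\pm y}{\sqrt\kappa}\big)/\Gamma_b\big(\frac{1-t+W'\pm y}{\sqrt\kappa}\big)$, where $h=h_y$, normalized to equal $1$ at $h=0$. Our $M_{W,W'}$ is its Weierstrass product.

We need three elementary estimates. The number of $\mu=2m+2tn$ below $X$ is $X^2/(8t)+O(X+1)$, and
$$\log D_{y_1,y_2}(h_y)=\text{const}+\int_{y_1}^{y_2}\sum_\mu\frac{2y^2}{(u+\mu)((u+\mu)^2-y^2)}\,du .$$
Comparing the sum with an integral gives, as $y\to\infty$,
$$\log|D_{y_1,y_2}(h_y)|=\begin{cases}O(|y|\log|y|)&\text{if }\operatorname{Im}y\ge\delta,\\[2pt] -\frac{\pi}{4t}(y_2-y_1)\operatorname{Im}y+o(|y|)&\text{if }\operatorname{Im}y\ge\delta|y|.\end{cases}\tag{3.1}$$
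Similarly, for fixed $a>0$ and $h<0$, as $W\to\infty$,
$$\log M_{W,W+a}(h)=8tha\sum_\mu(W+\mu)^{-3}+O(W^{-2})=\frac{ah}W+O(W^{-2}).\tag{3.2}$$

## 4. Proof of Theorem 4 (Law of the extremal distance)

Take $\Omega=\mathbb H$, with the arc $[e^{-\ell},1]$, and let $x=1-e^{-\ell}$. Then $r$ and $q$ agree with those of Section 2.1. The curve avoids the arc exactly when $\ell<f(+\infty)$, and in that case $R=r(f^{-1}(\ell))$.

For the weights $(0,0,\Delta_W,\Delta_W)$, define $B_h^W(\ell)=\mathcal F(x)$ and $b_h^W(\ell)\,d\ell=\mathcal F^*(x)\,dx$. By (2.2) and (2.3),
$$B_h^W=(16q)^h\,\Pi_WH_W,\qquad b_h^W\,d\ell=(16q)^{-h}\,\frac{H_W^*}{\Pi_W}\,\frac{dq}q.\tag{4.1}$$
These series begin with $\ell^h$ and $\ell^{-h-1}$. Write $\langle B,b\rangle=\operatorname{Res}_{\ell=0}B\,b\,d\ell$. Lemma 7 says that
$$\langle B^W_{h-N},b^W_h\rangle=\mathbf 1_{N=0}\qquad(N\ge0).\tag{4.2}$$

Fix $h_-<0$ such that the half-plane $\operatorname{Re}h\le h_-$ lies in $\{h_y:\operatorname{Im}y\ge1\}$. Write $f^*b=(b\circ f)f'$.

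**Proposition 10.** *For real $h\le h_-$ and all $\ell>0$,*
$$\mathbb E\big[f_{W,W'}^*b_h^{W'}(\ell)\big]=M_{W,W'}(h)\,b_h^W(\ell).$$

By Lemma 6, $\ell^{h+1}b_h^{W'}(\ell)$ is holomorphic in $\mathbb S$. By the Schwarz lemma and Koebe's distortion theorem, $\ell^{h+1}f^*b^{W'}_h(\ell)$ is holomorphic there too, with deterministic bounds on compact sets. It therefore suffices to prove Proposition 10 for formal series at $0$. We do this in two steps.

### 4.1. Step 1: the case $W'=W+2$

Here the curve is SLE$(\kappa,\rho)$ with $\rho=W-2$. Let $U_\sigma$ be its driving function, $O_\sigma\ge U_\sigma$ its force point, and $g_\sigma$ its Loewner maps. Let $T\le\infty$ be the time at which $1$ is swallowed. Put
$$\phi_\sigma=\frac{g_\sigma-O_\sigma}{g_\sigma(1)-O_\sigma},\qquad w_\sigma=\frac{g_\sigma(1)-U_\sigma}{g_\sigma(1)-O_\sigma}\ge1,$$
and define $f_\sigma$ from $\phi_\sigma$ as in Section 3.

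As $\sigma\uparrow T$, the curve either closes the component of $1$ or tends to $\infty$. In both cases the harmonic measure of the boundary to the left of the tip, seen from that component, tends to $0$. Carathéodory convergence then gives $f_\sigma\to f$ and $w_\sigma\to\infty$.

Apply Section 2.2 with $s=t$ and weights $(0,0,\Delta_W,\Delta_{W+2})$, so that
$$\nu_3=\frac W{2t}-1>-1,\qquad\nu_4=\nu_3+\frac1t>0.$$
Take the Frobenius solution $Z_0\sim(w-1)^{\rho/\kappa}$, and write
$$Y=(w-1)^{-\rho/\kappa}Z=\sum_Nx^{h+N}Y_N(w).$$
The exponents of $Y_0$ at infinity are $0$ and $-\nu_4$. By (B1), each $Y_N$ is smooth on $[1,\infty)$ and has a finite limit at $\infty$. By (B2),
$$Y|_{w=1}=B_h^{W+2},\qquad Y|_{w=\infty}=Y_0(\infty)\,B_h^W .$$

The function $(w-x_3)^{\rho/\kappa}$ also solves (2.4), with the same covariance as $Z$. So their ratio $Y$ is annihilated by the generator of SLE$(\kappa,\rho)$. This is the usual link between null vectors and martingales [BB].

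Substitute $w_\sigma$ for $w$ and $f_\sigma^{-1}(\ell)$ for $\ell$ in $Y$. The coefficient of $\ell^{h+n}$ is a smooth function of $U_\sigma$, $O_\sigma$ and finitely many derivatives of $g_\sigma$ at $1$. By Itô's formula it is a local martingale. Collisions of $U$ and $O$ contribute nothing, because for $\rho>-2$ the drifts are absolutely continuous and the collision times have measure zero.

By Koebe's theorem, $f_\sigma^{-1}(\ell)=J\ell\,(1+\sum_{k\ge1}c_k(J\ell)^k)$, where $J=1/f_\sigma'(0)\ge1$ and $|c_k|\le C^k$. The local martingale is therefore $O(J^{h+n})$, and it is bounded if $h+n\le0$. Optional stopping at order $n=0$ identifies $Y_0(\infty)=1/M_{W,W+2}(h)$. In general it gives
$$\mathbb E[B_h^W\circ f^{-1}]=M_{W,W+2}(h)\,B_h^{W+2}\quad\text{through order }\ell^{h+n},\text{ if }h+n\le0 .$$

Apply this with $h-N$ in place of $h$, and $n=N$. Since residues are invariant under changes of variable,
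$$\langle B^W_{h-N},\mathbb E f^*b_h^{W+2}\rangle=\langle\mathbb E[B^W_{h-N}\circ f^{-1}],b_h^{W+2}\rangle=M_{W,W+2}(h)\,\mathbf 1_{N=0}.$$
These pairings determine a series in $\ell^{-h-1}\mathbb C[[\ell]]$. Comparing with (4.2) proves the case $W'=W+2$.

### 4.2. Step 2: arbitrary $W'$

We shift both parameters to infinity, as in the Bohr–Mollerup theorem. On $\ell^{-h-1}\mathbb C[[\ell]]$, with basis $e_j=\ell^{j-h-1}$, define
$$P_{W,W'}=\mathbb E[f^*_{W,W'}]/M_{W,W'}(h).$$
Theorem 8 gives $P_{W,W''}=P_{W,W'}P_{W',W''}$. With Step 1, this yields for every $n$
$$P_{W,W'}b_h^{W'}-b_h^W=P_{W,W+2n}\Big(P_{W+2n,W'+2n}\,b_h^{W'+2n}-b_h^{W+2n}\Big).\tag{4.3}$$

The Taylor coefficients of $f/f'(0)$ have deterministic bounds. Hence
$$f^*e_j=f'(0)^{j-h}\Big(e_j+\sum_{k>j}O(1)\,e_k\Big),$$
with constants depending only on $h,j,k$. So $P$ is triangular, and by Theorem 9 the coefficients of $Pe_j$ are $O(M(h-j)/M(h))$. The diagonal coefficient equals this ratio. By (3.2):

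- the entries of $P_{W+2n,W'+2n}$ are $O(1)$, and its diagonal entries tend to $1$;
- the coefficients of $P_{W,W+2n}\,e_k$ are $O(n^{-k})$, since $M_{W,W+2n}(h)\asymp n^h$.

In (2.1), $\varrho_Y(\Delta,\Delta)$ depends on $\Delta$ only through the parts $n_i\ge2$. It thus has degree at most $|Y|/2$ in $\Delta$. So the coefficient of $e_k$ in $b_h^W$ is a polynomial of degree at most $k$ in $W$.

It follows that the coefficient of $e_k$ in the bracket of (4.3) is $o(n^k)$, because the terms of order $n^k$ cancel. Every coefficient of the right side of (4.3) therefore tends to $0$. The left side does not depend on $n$, so it vanishes. This proves Proposition 10. ∎

### 4.3. Step 3: inversion

Let $g(r)=\mathbb P(R>\varepsilon)/\Pi_{W'}(q)$. This function is bounded and vanishes for $r\le\varepsilon$. Integrate Proposition 10 over $\{\ell:r(\ell)>\varepsilon\}$ and change variables by $f$. By (4.1),
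$$\mathcal T(h):=\pi\int_0^\infty g(r)\,q^{-h}H^*_{W'}(h,q)\,dr=M_{W,W'}(h)\,I_\varepsilon(h).$$
This extends analytically to $\operatorname{Re}h\le h_-$.

Termwise integration and Lemma 6 give $|I_\varepsilon(h_y)|\le Ce^{\pi\varepsilon\operatorname{Re}h_y}$ for $\operatorname{Im}y\ge1$. By (3.1), $\mathcal T$ is integrable on the line $\operatorname{Re}h=h_-$. We claim that, for almost every $r$,
$$g(r)=\frac1{2\pi i}\int_{\operatorname{Re}h=h_-}\mathcal T(h)\,q^hH_{W'}(h,q)\,dh.\tag{4.4}$$

Let $\hat g(h)=\pi\int g\,q^{-h}dr$, and let $\mathcal L^{-1}$ denote the inverse of this Laplace transform. Write $H_j,H_k^*$ for the coefficients of $H_{W'},H_{W'}^*$. Then $\mathcal T(h)=\sum_kH_k^*(h)\hat g(h-k)$, so the right side of (4.4) is
$$\sum_{j,k}q^j\,\mathcal L^{-1}\big[H_jH_k^*\;\hat g(\cdot-k)\big]=\sum_{j,k}q^{j+k}\,\mathcal L^{-1}\big[(H_jH_k^*)(\cdot+k)\;\hat g\big].$$

On the half-plane, $|H_jH_k^*|\le C_\delta e^{\delta(j+k)}$ for every $\delta>0$, and $\hat g(\cdot-k)$ has Hardy $H^2$ norm $O(e^{-\pi\varepsilon k})$. By Plancherel's theorem the series converges absolutely in $L^2_{\rm loc}(0,\infty)$. Group the terms by $j+k$. The second identity of Lemma 7 leaves only $\mathcal L^{-1}\hat g=g$, proving the claim.

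The right side of (4.4) is continuous, and $\mathbb P(R>\varepsilon)$ is monotone in $r$. Hence (4.4) holds for every $r$.

Finally, let $r>\varepsilon$. Between the vertical line and $\mathcal C$ the integrand is holomorphic, and it is bounded by $C|M_{W,W'}(h)|\,e^{-\pi(r-\varepsilon)\operatorname{Re}h}$. By (3.1) we may deform the line to $\mathcal C$. This proves Theorem 4. ∎

## 5. Proof of Theorem 1 (Hitting probabilities)

Assume $W<2t$, and put $p=t-W/2\in(0,t)$, so that $\Delta_W=h_p$. Jacobi's imaginary transformation gives
$$1/\Pi_W(q)\le Cr^{-C}e^{-\pi p^2/(4tr)}\qquad(r\le1).\tag{5.1}$$
We use Section 2 with
$$s=-1/t,\qquad(\nu_1,\nu_2,\nu_3,\nu_4)=(t-1,\;t-1,\;t-p,\;p),\qquad\nu=y .$$
The block in (2.7) is then $H_W^*(h_y,q)$. The point of this choice is that
$$\nu_3,\nu_4\in(0,1),\qquad|\nu_3|+|\nu_2|<1,\qquad|\nu_4|+|\nu_1|<1.\tag{5.2}$$
Let $\mathcal U=\{\operatorname{Im}y>0\}\cup\{|\operatorname{Re}y|<1+t\}$.

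### 5.1. Step 1: the dual block near $q=1$

**Lemma 11.** *For each $\delta>0$ there is $C$ such that, for $r\le1$ and $|\operatorname{Im}y|\ge1$,*
$$|H_W^*(h_y,q)|\le C\exp\big(\delta/r+\delta(\operatorname{Re}y)^2\big).$$
*This bound also holds locally uniformly for $y\in\mathcal U$. For $|\operatorname{Im}y|\ge1$ it holds for $\alpha$ and $\beta$ on $|\operatorname{Im}z|\le\pi r/4$, both for the original equation and for the flipped one.*

*Proof.* We first prove the bound for $\chi=\chi_y$ on the line $\operatorname{Im}z=\pi r/4$. As a function of $\operatorname{Re}z$ and of the time $\sigma=-\pi r/(4t)$, it solves
$$\partial_\sigma\chi=\chi''+i(2y-t)\chi'-V\chi .\tag{5.3}$$
This is a forward heat equation as $r$ decreases.

Near a given small $r$, rescale space by $r$ and time by $r^2$. The drift becomes $k=i(2y-t)r$. We have
$$\sum_m\sin^{-2}(z+i\pi rm)=r^{-2}\sum_n\sinh^{-2}\big((z+\pi n)/r\big)+O(1/r).$$
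So, up to a uniform $o(1)$, the rescaled potential consists of bumps spaced $\pi/(2r)$ apart. Each has the form
$$U(u)=\frac{a^2-\frac14}{\sinh^2u}-\frac{b^2-\frac14}{\cosh^2u},\qquad u\in\mathbb R+\tfrac{i\pi}4,$$
with $(a,b)=(\nu_3,\nu_2)$ or $(\nu_4,\nu_1)$.

*A bump has no bound state.* Suppose that $\varphi''=(U+\nu^2)\varphi$ with $\operatorname{Re}\nu>0$, and that $\varphi\ne0$ decays at both ends of the line. This is equation (2.6) with $z=iu$ and parameters $(a,b)$. So $\varphi$ is a multiple of $\psi_\nu$. By (2.10) and (5.2), it contains both $u^{1/2+a}$ and $u^{1/2-a}$ with nonzero coefficients.

Since $U$ is even, decay at $-\infty$ forces $\varphi(e^{i\pi}u)$ to be proportional to $\varphi(u)$. This is impossible, because $e^{i\pi a}\ne e^{-i\pi a}$.

*Claim.* For each $\delta>0$ there are $T,\epsilon,r_0>0$ with the following property. If $r\le r_0$ and $|\operatorname{Im}k|\le\epsilon$, then $\|\chi\|_\infty$ grows by a factor at most $e^{\delta T}$ in rescaled time $T$.

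The kernel of $e^{T(\partial^2+k\partial)}$ has modulus $e^{(\operatorname{Im}k)^2T/4}$ times the kernel of a Brownian motion with drift $\operatorname{Re}k$. We distinguish two cases.

Suppose first that $|\operatorname{Re}k|\ge k_0$, with $k_0$ large. The expected occupation density of this motion up to time $1$ is at most $C/|\operatorname{Re}k|$, with exponential decay outside an interval of length $|\operatorname{Re}k|$. The expected integral of the modulus of the potential up to time $1$ is therefore at most $C/k_0+o(1)$ as $r\to0$. Duhamel's series gives the claim for any $T\ge1$, once $k_0$ is large and $\epsilon,r_0$ are small.

Now let $k\in[-k_0,k_0]$, and consider $L_k=\partial^2+k\partial-U$ on $C_0(\mathbb R)$. As $U$ is relatively compact, the spectrum of $L_k$ in $\operatorname{Re}\mu>0$ consists of eigenvalues. An eigenfunction multiplied by $e^{ku/2}$ would solve $\varphi''=(U+\nu^2)\varphi$, with $\nu^2=\mu+k^2/4$ and $\operatorname{Re}\nu>|k|/2$. It would then decay at both ends, which we have excluded.

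The semigroup is analytic, so its growth bound equals its spectral bound and is at most $0$. By norm continuity in $k$ and compactness, $\|e^{TL_k}\|\le Ce^{\delta T/2}$ for all $T$, uniformly in a complex neighbourhood of $[-k_0,k_0]$. Choose $T\ge1$ with $2C\le e^{\delta T/2}$. As $r\to0$ the bumps separate. By Duhamel's series and Gaussian tails, the norm of the true propagator over time $T$ is at most $Ce^{\delta T/2}+o(1)$. This proves the claim.

Let $r_1=\min(r_0,\epsilon/(2|\operatorname{Re}y|+1))$. Lemma 6 bounds $\chi$ for $r\in[r_0,1]$. On $[r_1,r_0]$, the bound $|V|\le C/r^2$ in (5.3) gives a growth factor at most
$$\exp\big(C/r_1+Cr_0(1+|\operatorname{Re}y|)^2\big).$$
Below $r_1$, iterating the claim gives a factor $O(e^{C\delta/r})$. The constants $C$ in these exponents do not depend on $\delta$ or $r_0$. Taking both small proves the bound for $\chi$.

Next write $\chi_y(\zeta,0)=\sum a_n\zeta^n$. By (2.8), $|a_n|\le C|n+y|^{-1}\sum_{m<n}|a_m|$. So $|a_n|\le Cn^C$, uniformly in $|\operatorname{Im}y|\ge1$. This function and its derivative are therefore $O(r^{-C})$ on our line.

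Now (2.9) bounds $\alpha$ and $\beta$ on the line, and parity and the maximum principle bound them in the strip. The flipped equation has the same functions $\chi$, so the same argument applies to it. Then (2.7) bounds $H_W^*$.

The argument is also uniform for $y$ in compact sets avoiding a discrete subset of $\mathbb R$. The coefficients of $H_W^*$ have no poles in $\mathcal U$, so the maximum principle in $y$ removes these exceptions. ∎

### 5.2. Step 2: a shift equation

By Lemma 11 and (5.1), the limit $I(y)=\lim_{\varepsilon\to0}I_\varepsilon(h_y)$ exists on $\mathcal U$, away from $h_y=0$. Termwise integration produces poles only at $h=0,1,2,\dots$, and only the first of these occurs in $\mathcal U$. Thus $-h_yI(y)$ is holomorphic in $\mathcal U$, even in the strip $|\operatorname{Re}y|<1+t$, and equal to $1$ where $h_y=0$.

We now use a version of Teschner's shift argument [Te].

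**Lemma 12.** *For $|\operatorname{Re}\lambda|<1$, we have $n(\lambda)I(t+\lambda)=n(-\lambda)I(t-\lambda)$, where*
$$n(\lambda)=\frac{\Gamma\big(\frac{2+\lambda}2\big)\Gamma\big(\frac{1+t+\lambda}2\big)\Gamma\big(\frac{2+t+\lambda}2\big)}{\Gamma\big(\frac{1+\lambda}2\big)\Gamma\big(\frac{2t-1+\lambda}2\big)\Gamma\big(\frac{1+2p+\lambda}2\big)}.$$

*Proof.* By analytic continuation we may take $\lambda$ purely imaginary and large.

The function $(w-x_3)^{(1+p)/2-t}$ solves (2.4) with $s=1/t$ and weights $(0,0,h_{t-p},h_p)$. Its elliptic form is
$$\Psi=\frac{q^{(1-\mathsf c)/24}}{\Pi_W(q)}\Big(\frac{\theta_1(z)}{\theta_1'(0)}\Big)^{\frac12+p-t}\Big(\frac{\theta_2(z)}{\theta_2}\Big)^{\frac12-p}\Big(\frac{\theta_3(z)\theta_4(z)}{\theta_3\theta_4}\Big)^{t-\frac12}.$$
We pair it with the following solution for $s=-1/t$:
$$\Psi^*=d(\lambda;1-t,1-t)\,\Psi_{t+\lambda}-d(-\lambda;1-t,1-t)\,\Psi_{t-\lambda}.$$

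The flip sends $\Psi_{t\pm\lambda}$ to the solution of index $\mp\lambda$. By (2.10), the chosen coefficients cancel the exponent $\frac12+(1-t)$. By Lemma 5, the flip of $\Psi^*$ is therefore $z^{t-1/2}$ times an even holomorphic function near $0$. This persists at $t=1$ by continuity. The flip of $\Psi$ has the same form.

Apply Stokes' theorem to the closed form (2.11) on the region
$$z=i\pi r\vartheta/2,\qquad0<\vartheta<1,\quad r_1<r<r_2 .$$
The product $\Psi\Psi^*$ is $O(\vartheta^{1+2p-2t}(1-\vartheta)^{2t-1})$, which is integrable in $\vartheta$. The four sides contribute as follows.

- At $\vartheta=1$, the Wronskian of the flipped solutions is $O(z^{2t})$. There is no contribution.
- At $r=r_1\to0$, Jacobi's transformation, (5.1) and Lemma 11 bound the contribution by $C\exp\big((\delta-\frac{\pi p^2}{4t})/r_1\big)$, which tends to $0$. Here we use Lemma 5 for $\vartheta\le\frac12$ and its flipped version for $\vartheta\ge\frac12$.
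- At $r=r_2\to\infty$, the function $\Psi^*$ carries the factor $q^{|\lambda|^2/(4t)}$. All other factors grow at an exponential rate independent of $\lambda$. The contribution tends to $0$.
- At $\vartheta=0$, the Wronskian picks out the coefficient of $z^{1/2+t-p}$ in $\Psi^*$, with error $O(z^{2+2p-2t})$.

By (2.7) and (2.10), the limit of the Wronskian at $\vartheta=0$ is a nonzero constant times
$$\sum_\pm\pm\,d(\pm\lambda;1-t,1-t)\;d(t\pm\lambda;t-p,p)\;q^{-h_{t\pm\lambda}}\,\frac{H_W^*(h_{t\pm\lambda},q)}{\Pi_W(q)}.$$
Its integral against $dq/q$ over $(0,1)$ thus vanishes. By the duplication formula, the product of the two factors $d$ is a constant times $n(\pm\lambda)$. ∎

### 5.3. Step 3: identification of the limit

Telescoping the product $D$ in its second index shows that
$$\frac{\Gamma\big(\frac{y_1-t+\lambda}2\big)}{\Gamma\big(\frac{y_2-t+\lambda}2\big)}\;D_{y_1,y_2}(h_{t+\lambda})$$
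is even in $\lambda$. Apply this to the three factors of $A_W$, using $1+3t-W=1+t+2p$ and $4t\,h_{t+\lambda}=(\lambda+1)(\lambda+2t-1)$. We find that $A_W(h_y)/h_y$ also satisfies the equation of Lemma 12.

The function $A_W(h_y)$ has no zeros or poles in $\mathcal U$. Hence
$$E(y)=-h_yI(y)/A_W(h_y)$$
is holomorphic in $\mathcal U$, and it satisfies $E(\lambda+t)=E(t-\lambda)=E(\lambda-t)$. It therefore extends to an entire function of period $2t$.

On $|\operatorname{Re}y|\le t$, Lemmas 6 and 11 show that $I$ is bounded at infinity. By (3.1),
$$|E(y)|\le\exp\Big(\frac{\pi p}{2t}|\operatorname{Im}y|+o(|y|)\Big).$$
Since $p<2$, all nonconstant Fourier coefficients of $E$ vanish. Evaluating at $h_y=0$ gives $E=1$, that is,
$$I(y)=-A_W(h_y)/h_y .$$

On $\mathcal C$, Lemma 11 and (5.1) give $|I(y)-I_\varepsilon(h_y)|\le o(1)\,e^{\delta(\operatorname{Re}y)^2}$ as $\varepsilon\to0$, for every $\delta>0$. Moreover $|q^{h_y}|\le Ce^{-\pi r(\operatorname{Re}y)^2/(4t)}$. With (3.1) and Lemma 6, we may let $\varepsilon\to0$ in Theorem 4. Since $R>0$ exactly when $\gamma$ avoids the arc, Theorem 1 follows. ∎

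*Proof of Corollary 3.* By Lemma 6 and (3.1), we may move the contour to $\operatorname{Im}y=\delta$. Formula (2.1) gives $\mathcal F=x^h(1+\frac h2x+\cdots)$, and $x=16q(1-8q+\cdots)$. Hence $\Pi_{W'}H_{W'}=1+O(q^2)$, uniformly on the contour.

Replacing this factor by $1$ costs $O\big(q^{2-((1-t)^2+\delta^2)/(4t)}\big)$. This is $o(q)$ for $\kappa\ge1$ and small $\delta$. The first two poles of the remaining integrand are at $0$ and $h_*<1$. Moving the contour past them gives $F=1-Kq^{h_*}+o(q^{h_*})$. ∎

## 6. Proof of Theorem 2 (Convergence of crossing probabilities)

Let $P^\delta$ be the crossing probability. Let $\gamma_b$ and $\gamma_d$ be the limits of the interfaces from $a$ to $b$ and from $a$ to $d$.

A red crossing forces the first discrete interface to reach $[cd]$. If there is no red crossing, a blue path with the complementary adjacency joins $[da]$ to $[bc]$. It forces the second interface to reach $[bc]$. Hitting a closed arc is a closed condition on curves, so (I) gives
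$$\limsup P^\delta\le\mathbb P(\gamma_b\text{ hits }[cd]),\qquad\limsup(1-P^\delta)\le\mathbb P(\gamma_d\text{ hits }[bc]).$$

Since $\rho_-+\rho_+=\kappa-6$, the two curves can be coupled to agree until they first hit $[bd]$ [SW]. Almost surely they do not hit it at $b$, $c$ or $d$. If the hit is in $[cd]$, then $\gamma_d$ is cut off from $[bc]$. If it is in $[bc]$, then $\gamma_b$ is cut off from $[cd]$.

The two probabilities on the right therefore add up to $1$. Hence $P^\delta$ converges to the first of them, which is $1-F(r)$ by Theorem 1. ∎
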